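# The N-body Schrödinger equation on the line and in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponent of dispersion for $N$-body Schrödinger operators with nonnegative Schwartz interactions of arbitrary size. The masses and the space dimension are arbitrary. In particular, we cover dimensions one and two, where the Born series fails even at small coupling. For large $t$, the $L^1\to L^\infty$ norm of the propagator lies between $ct^{-n/2}$ and $C_\varepsilon t^{-n/2+\varepsilon}$, where $n$ is the number of degrees of freedom. For equal masses on the line, we also prove the sharp local decay rate $t^{-(N^2-1)/2}$. The proofs combine a multiple scattering expansion of bounded length, an oscillatory integral estimate based on the convexity of the action, and a barycentric dichotomy for the collision planes.

## 1. Introduction

### 1.1. Dispersive estimate

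On a Euclidean space $X$ of dimension $n$, the free Schrödinger equation is solved by convolution with
$$K_t^0(x)=(4\pi it)^{-n/2}e^{i|x|^2/4t}.$$
Hence
$$\|e^{it\Delta}\|_{L^1\to L^\infty}\le C|t|^{-n/2}.\tag{1.1}$$
The stability of (1.1) under a decaying potential is well understood. It was proved by Journé, Soffer and Sogge [JSS91] for $n\ge3$, by Weder [Wed00] and Goldberg and Schlag [GS04] for $n=1$, and by Schlag [Sch05] for $n=2$. See also [EKMT16], and [RSS05] for potentials moving on prescribed straight lines.

Much less is known for $N\ge3$ interacting particles in $\mathbb R^d$, with Hamiltonian
$$H=-\sum_{i=1}^N\frac{\Delta_{x_i}}{2\mathfrak m_i}+\sum_{i<j}V_{ij}(x_i-x_j).\tag{1.2}$$
The potential no longer decays at infinity. Asymptotic completeness [SS87, Gra90, Yaf93] and propagation of singularities [Vas01] are available, but they give no pointwise rate. Hong [Hon17] proved Strichartz estimates for small interactions in dimension $d\ge3$, and the removal of smallness is listed as a problem in [Zha23]. Two-cluster thresholds are analyzed in [SW23], whereas the threshold relevant here is that of total break-up. On the line, even the stationary scattering of three repulsive particles is delicate, see [BL14]. We know of no published estimate of type (1.1) for non-integrable systems (1.2) with $N\ge3$.

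Dimensions $d=1,2$ present a difficulty of their own. Relative to the free kernel, the first Born term grows like $t^{1/2}$ when $d=1$ and like $\log t$ when $d=2$. On the line, slow particles are totally reflected however weak the interaction is. Thus there is no perturbative regime, and repeated collisions contribute to leading order. In this paper we show that they cannot change the exponent in (1.1).

### 1.2. Statements of main results

Let $(X^\alpha)$ be a finite family of nonzero subspaces of $X$. Denote by $X_\alpha=(X^\alpha)^\perp$ the *collision planes*, and by $x^\alpha,x_\alpha$ the corresponding components of $x$. We consider
$$H=-\Delta+V,\qquad V(x)=\sum_\alpha V_\alpha(x^\alpha),\qquad 0\le V_\alpha\in\mathcal S(X^\alpha).\tag{1.3}$$
This includes (1.2), with $n=d(N-1)$ once the center of mass is removed. Let $K_t(x,y)$ be the kernel of $U(t)=e^{-itH}$.

**Theorem 1.1 (Dispersive estimate).** *Let $H$ be as in (1.3). For every $\varepsilon>0$, there is $C_\varepsilon$ such that*
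$$|K_t(x,y)|\le C_\varepsilon\,|t|^{-n/2}\langle t\rangle^{\varepsilon}\qquad\forall\,t\neq0,\ \forall\,x,y\in X.$$
*Moreover $\sup_{x,y}|K_t(x,y)|\ge c|t|^{-n/2}$ for $|t|\ge1$.*

**Remark 1.2.** No smallness, symmetry, monotonicity or spectral condition is assumed. By interpolation,
$$\|U(t)\|_{L^{q'}\to L^q}\le C_\varepsilon|t|^{-n(\frac12-\frac1q)}\langle t\rangle^\varepsilon\qquad(2\le q\le\infty).$$
The theorem identifies the decay exponent. We do not prove the endpoint $\varepsilon=0$.

On the line, the decay in bounded regions is much faster, and we obtain it without loss.

**Theorem 1.3 (Local decay on the line).** *Let $X=\{x\in\mathbb R^N:\sum x_i=0\}$ and $H=-\Delta+\sum_{i<j}V_{ij}(x_i-x_j)$, where $0\le V_{ij}\in\mathcal S(\mathbb R)$ and no $V_{ij}$ vanishes identically. Set $D=N^2-1$. There are $C,k>0$ such that*
$$|K_t(x,y)|\le C\,\langle x\rangle^k\langle y\rangle^k\,|t|^{-D/2}\qquad\forall\,|t|\ge1.$$
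*If the $V_{ij}$ have compact support, then $\limsup_{t\to\infty}t^{D/2}|K_t(x,x)|>0$ for every $x$.*

**Remark 1.4.** For $N=2$ this is the classical rate $t^{-3/2}$, see [EKMT16]. In general it is the rate of free fermions, although the particles here are distinguishable and the interactions may be arbitrarily weak.

### 1.3. Layout

Section 2 collects a priori bounds and the geometry of the collision planes. In Section 3 we expand $U(t)$ into chains of free propagators of bounded length, and we estimate each chain by convexity. Section 4 contains the proofs of both theorems.

## 2. Preliminaries

We take $t>0$ and write $p=-i\nabla$. Fix an even cutoff $\chi\in C_c^\infty([-2,2])$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The letter $\lambda$ denotes a power of $2$, and $\mathsf H=H/\lambda^2$. A *subsystem* is an operator on $L^2(X)$ obtained from $H$ by deleting some potentials.

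Since $V\ge0$, the heat kernel of $H$ is dominated by that of any subsystem. Moreover, if $B$ is a ball of radius $\rho$ and $B'$ is the concentric ball of half the radius, then
$$\rho\|\nabla u\|_{L^2(B')}+\rho^{n/2}\sup_{B'}|u|\lesssim\sum_{j\le n}\|(\rho^2H)^ju\|_{L^2(B)},\tag{2.1}$$
uniformly over nonnegative potentials. This follows from Caccioppoli's inequality, and from the local estimates for subsolutions applied repeatedly to $-\Delta|u|\le|Hu|$.

### 2.1. A priori bounds

Write $K_t(x,y)=a(t,x,y)K_t^0(x-y)$. Then
$$t\partial_ta=-(x-y)\cdot\nabla_xa+it(\Delta_x-V)a.\tag{2.2}$$

**Lemma 2.1.** *There is $C_0=C_0(n)$ such that*
$$|\partial_{x,y}^\beta a|\le C_\beta\langle t\rangle^{C_0(1+|\beta|)}.$$
*If $a'$ corresponds to the subsystem without $V_\alpha$, then for $t\ge1$,*
$$|a-a'|\le Ct^{C_0}(|x^\alpha|+|y^\alpha|)^{-1}.$$
*The constants are uniform for potentials in bounded subsets of the Schwartz spaces.*

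*Proof.* Write $V=\int e^{i\xi\cdot x}\widehat V(d\xi)$, where the measure $\widehat V$ has finite moments. The Dyson series gives
$$a=\sum_k(-i)^k\int_{0<s_1<\dots<s_k<t}ds\int e^{i\sum_j\xi_j\cdot(y+s_j(x-y)/t)}\,e^{iq(t,s,\xi)}\prod_j\widehat V(d\xi_j),$$
with $q$ real and independent of $x,y$. This settles the case $t\le1$.

For $t\ge1$, set $\Omega(t,s)=e^{-it\Delta}U(t-s)e^{is\Delta}$. This is the unitary propagator generated by $V(x+2tp)$. By Duhamel's formula, its $k$-fold commutators with components of $x$ and $p$ are $O(t^{2k})$ for $0\le s\le t$. By Beals's theorem [Zwo12, Ch. 8], $\Omega(t,0)$ has kernel $(2\pi)^{-n}\int e^{i(x-y)\cdot\xi}\omega(y,\xi)\,d\xi$, where $|\partial^\beta\omega|\lesssim t^{2|\beta|+C}$. Completing the square gives
$$a(t,x,y)=(e^{-i\Delta_\xi/4t}\omega)\big(y,\tfrac{x-y}{2t}\big),$$
and the first estimate follows.

Next,
$$\Omega(t,0)-\Omega'(t,0)=-i\int_0^t\Omega(t,s)\,V_\alpha(x^\alpha+2sp^\alpha)\,\Omega'(s,0)\,ds.$$
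Apply the symbol calculus [Zwo12, Ch. 4] with the order function $\langle y^\alpha+2s\xi^\alpha\rangle^{-2}$, whose constants are polynomial in $t$. We obtain
$$|a-a'|\lesssim t^{C}\int_0^1\langle y^\alpha+s(x-y)^\alpha\rangle^{-2}ds\lesssim t^C(|x^\alpha|+|y^\alpha|)^{-1}.\qquad\square$$

### 2.2. Maximal and minimal velocity

We use the following theorem [HSS99, Theorem 1.1]. Let $\mathsf H,A$ be self-adjoint, and assume that all commutators $\operatorname{ad}_A^kf(\mathsf H)$ with $f\in C_c^\infty$ are bounded. Assume also that $i[\mathsf H,A]\ge\theta>0$ on the spectral subspace of an open interval $I$. Then, for $\phi\in C_c^\infty(I)$, $0<\vartheta<\theta$ and every $k$,
$$\|\mathbf 1_{A\le a+\vartheta s}\,e^{-is\mathsf H}\phi(\mathsf H)\,\mathbf 1_{A\ge a}\|\le C_ks^{-k}\qquad\text{uniformly in }a\in\mathbb R.\tag{2.3}$$

**Lemma 2.2.** *There are $c_1,C_1>0$ such that the following bounds hold for all $\lambda$, all $r\ge1/\lambda$ and all $k$. Only the constants $C_k$ depend on $\phi$.*

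(i) *If $\phi\in C_c^\infty([-32,32])$, $\operatorname{dist}(\Omega,\Omega')\ge r$ and $0\le\lambda t\le c_1r$, then*
$$\|\mathbf 1_{\Omega'}U(t)\phi(\mathsf H)\mathbf 1_\Omega\|\le C_k(\lambda r)^{-k}.$$

(ii) *If $\phi\in C_c^\infty([\frac1{16},16])$ and $\lambda t\ge C_1r$, then*
$$\|\mathbf 1_{|x|\le r}U(t)\phi(\mathsf H)\mathbf 1_{|x|\le r}\|\le C_k(\lambda r)^{-k}.$$

*Proof.* (i) Let $F(s)=e^{-its^2}\phi(s^2/\lambda^2)$. Then
$$U(t)\phi(\mathsf H)=\frac1{2\pi}\int\widehat F(u)\cos(u\sqrt H)\,du.$$
By finite propagation speed, only $|u|\ge r$ contributes. There $|\widehat F(u)|\lesssim\lambda(\lambda|u|)^{-k}$ by nonstationary phase.

(ii) We use a rescaled Mourre estimate, as in [BH10, BB21]. Discard the zero potentials. Let $A=\frac12(x\cdot p+p\cdot x)$, and let $h_\alpha=-\Delta+V_\alpha$ on $X^\alpha$. The Hardy and Poincaré inequalities give
$$\|\nabla u\|+\|\langle x\rangle^{-3/2}u\|\lesssim\|h_\alpha^{1/2}u\|.$$
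Hence each $\operatorname{ad}_A^kH$ is form bounded by $H$. By the Helffer–Sjöstrand formula, $\operatorname{ad}_A^kf(\mathsf H)$ is bounded uniformly in $\lambda$.

The same inequality shows that $\langle x\rangle^{-2}h_\alpha^{-1/2}$ is compact. Since $(sh_\alpha)^{1/2}e^{-sh_\alpha}\to0$ strongly as $s\to\infty$, domination of heat kernels yields
$$\|\langle x^\alpha\rangle^{-2}e^{-\mathsf H}\|=o(\lambda)\qquad\text{as }\lambda\to0.$$
The same bound is trivial as $\lambda\to\infty$. Now $i[H,A]=2H-2V-x\cdot\nabla V$. Therefore $i[\mathsf H,A]\ge\frac1{32}$ on the spectral subspace of $(\frac1{32},32)$, for all but finitely many $\lambda$. We apply (2.3) to the direct sum over these $\lambda$, which makes it uniform.

For the remaining $\lambda$, we use the $N$-body Mourre estimate. It holds near every positive energy, because there are no positive eigenvalues or thresholds [PSS81, FH82], [DG97, §§6.4–6.5]. After a partition of unity in energy, (2.3) thus holds for all $\lambda$, with $s=\lambda^2t$ and a fixed $\vartheta$.

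It remains to convert localization in $x$ into localization in $A$. Fix $\widetilde\phi\in C_c^\infty((\frac1{32},32))$ equal to $1$ on $[\frac1{16},16]$. For $\|f\|=1$, put
$$v=\widetilde\phi(\mathsf H)\mathbf 1_{|x|\le r}f,\qquad Y=\chi(|x|/2r)\,\chi(\mathsf H/32).$$
Then $\|AY\|\le a_0/2$ with $a_0=C\lambda r$, and $v-Yv=O(a_0^{-\infty})$ by (i). With $\Pi=\mathbf 1_{|A|\ge a_0}$, we have $\|\Pi Y\|\le\frac12$ and
$$\Pi v=(1-\Pi Y)^{-1}\Pi Y\,(1-\Pi)v+O(a_0^{-\infty}).$$
The operator $(1-\Pi Y)^{-1}\Pi Y$ has bounded iterated commutators with $A$. Hence $\mathbf 1_{|A|\ge2a_0}v=O(a_0^{-\infty})$. We conclude by (2.3) with $a=-2a_0$, as soon as $\vartheta\lambda^2t\ge4a_0$. $\square$

### 2.3. Collision planes

The next lemma combines the convex functions of Graf and Yafaev [Gra90, Yaf93] with a dichotomy of the kind established for root systems in [AZ20], [AMPVZ23, Theorem 2.1].

**Lemma 2.3.** *For every $\delta>0$, there are a finite set $\mathcal P\subset X\setminus\{0\}$ and $\gamma\in(0,1)$ with the following properties. The function $m_{\mathcal P}(x)=\max_{\Lambda\in\mathcal P}\Lambda\cdot x$ lies between $|x|$ and $2|x|$. If $x\neq0$ and $\Lambda\cdot x\ge(1-\gamma)m_{\mathcal P}(x)$, then the angle between $\Lambda$ and $x$ is at most $\delta$, and for every $\alpha$,*

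- *either $\Lambda\in X_\alpha$,*
- *or $|x^\alpha|\ge\gamma|x|$.*

*Proof.* Let $\eta$ be small. Let $Y$ run over $X$ and the nonzero intersections of collision planes. Take an $\eta^n$-net of the unit sphere of $Y$, and dilate it by $1+\eta^{\dim Y}$. Let $\mathcal P$ be the union of these sets. The bounds on $m_{\mathcal P}$ and on the angle are clear.

By compactness, it suffices to show that if $x\in X_\alpha$ is a unit vector, then every maximizer $\Lambda$ lies in $X_\alpha$. Suppose that $\Lambda$ comes from $Y\not\subset X_\alpha$, with $\dim Y=j$. Since $\Lambda\cdot x\ge1$, the point $x$ is within $O(\eta^{j/2})$ of $Y$, hence of $Y\cap X_\alpha$. The latter space has dimension $1\le i<j$. Its net contains a point $\Lambda'$ with
$$\Lambda'\cdot x\ge(1+\eta^i)(1-C\eta^j)>1+\eta^j\ge\Lambda\cdot x,$$
a contradiction. $\square$

Let $(\xi_\Lambda)$ be independent random variables with a smooth density supported in $[1,1+\gamma/8]$. Set
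$$m(x)=\mathbb E\max_{\Lambda}\xi_\Lambda\,\Lambda\cdot x=\int_0^\infty\Big(1-\prod_\Lambda\mathbb P(\xi_\Lambda\Lambda\cdot x\le s)\Big)ds.\tag{2.4}$$
This function is convex, homogeneous of degree one and smooth off the origin. It satisfies $m_{\mathcal P}\le m\le(1+\gamma/8)m_{\mathcal P}$. By the dichotomy, $\nabla m\in X_\alpha$ wherever $|x^\alpha|<\gamma|x|$.

## 3. Multiple scattering expansion of the propagator

### 3.1. Estimate of a chain

A *bump* on a closed convex set $\Omega$ is a smooth function $a$ supported in $\Omega$ such that
$$|\partial_{e_1}\cdots\partial_{e_k}a|\le C_k\qquad\forall\,k\ge0,\ \forall\,e_1,\dots,e_k\in\Omega-\Omega.$$
A product of bumps is a bump on the intersection of their sets.

A *link* is a family of operators $L(t)$ with kernel $a(t,x,y)K_t^0(x-gy)$. Here $g$ is an affine isometry, and $a$ is a bump on $I\times\Omega\times\Omega'$, with $I\subset[\tau,4\tau]$ for some $\tau>0$.

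A *gate* is an operator $r^{-2}c(x)$ or $r^{-1}c(x)\partial_e$. Here $e$ is a unit vector in a subspace $Y$ of dimension at least two, and $c$ is a bump on a convex set whose projection on $Y$ lies in the ball of radius $r$.

A *chain* is a convolution in time
$$L_k*G_{k-1}L_{k-1}*\cdots*G_1L_1$$
of links separated by gates.

**Theorem 3.1.** *The kernel of a chain is bounded by $Ct^{-n/2}$, where $C$ depends only on $n$, on the length $k$ and on the constants of the bumps.*

*Proof.* Denote the durations by $\tau_j$ and the positions by $y=w_0,w_1,\dots,w_k=x$. Put
$$v_j=\frac{w_j-g_jw_{j-1}}{2\tau_j}.$$
We may assume that the intermediate positions are bounded, by inserting wide cutoffs, which are bumps.

Let $L_q$ be a link whose time interval has the largest left endpoint. Then $\tau_q\asymp t$. The integration variable is $z=((\tau_j)_{j\ne q},w_1,\dots,w_{k-1})$. It ranges over a compact convex set $\Gamma$, defined by conditions $\tau_j\in I_j$ and $w_j\in\Omega_j$. The phase is $\Theta=\sum\tau_j|v_j|^2$.

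For $j<q$, let the derivative in $G_j$ act on $L_j$. For $j\ge q$, move it onto $L_{j+1}$ by an integration by parts. Each link other than $L_q$ is thereby paired with one gate, located at its end closer to $L_q$. If the derivative hits a bump, it produces a bump times $\mu$, where $\mu$ is the gauge of $e$ with respect to $\Omega_j-\Omega_j$. If it hits the exponential, it produces a component of the velocity of the paired link.

**Convexity.** Let $z^*$ minimize $\Theta$ on $\Gamma$, and denote values at $z^*$ by a star. Since $\tau_j$ and $\tau_jv_j$ are affine in $z$,
$$\Theta-\Theta^*=d\Theta(z^*)(z-z^*)+\sum_j\tau_j|v_j-v_j^*|^2.$$
The first term is nonnegative on $\Gamma$. Let $\mathcal E=(z-z^*)\cdot\nabla_z$. Then
$$\mathcal E\tau_j=\tau_j-\tau_j^*,\qquad\mathcal Ev_j=\frac{\tau_j^*}{\tau_j}(v_j-v_j^*),$$
$$\mathcal E\big(\tau_j|v_j-v_j^*|^2\big)=\Big(1+\frac{\tau_j^*}{\tau_j}\Big)\tau_j|v_j-v_j^*|^2.$$
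Hence $\mathcal E\Theta\ge\Theta-\Theta^*$, and $|\mathcal E^l\Theta|\lesssim\Theta-\Theta^*$ for $l\ge1$. Powers of $\mathcal E$ are bounded on bumps.

As in [BNW88], we integrate by parts repeatedly along rays, using
$$e^{i\Theta}=(1+i\mathcal E\Theta)^{-1}(1+\mathcal E)e^{i\Theta}.$$
This gains any power of $(1+\Theta-\Theta^*)^{-1}$. The kernel is therefore bounded by the integral over $\Gamma$ of
$$\prod_j\tau_j^{-n/2}\big(1+\tau_j|v_j-v_j^*|^2\big)^{-n-1},$$
multiplied by one factor for each gate.

**The positive integral.** Bound the factor $j=q$ by $Ct^{-n/2}$. Then integrate over the remaining links one at a time, moving outwards from $L_q$ on each side. Each integration is of the form
$$\int_Id\tau\int_\Omega\frac{dw}{\tau^{n/2}}\Big(1+\frac{|w-w'-2\tau v|^2}{\tau}\Big)^{-n-1}\frac1r\Big(\frac1r+\mu+\frac1{\sqrt\tau}+|e\cdot v|\Big),$$
with $w'$ and $v$ fixed. We claim that this is $O(1)$, uniformly in $w'$ and $v$. There are four terms.

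- The set $\Omega$ has width $O(r)$ in two orthogonal directions. Hence the Gaussian-type density has mass $O(r^2/\tau)$ on $\Omega$, which controls the first term.
- By the Hahn–Banach theorem, $\Omega$ lies in a slab of width $1/\mu$. It also has width $O(r)$ in a direction of $Y$ parallel to this slab. Hence the mass is $O(r/\mu\tau)$, which controls the second term.
- The mass is also $O(r/\sqrt\tau)$, which controls the third term.
- For the last term, integrate first over $e^\perp$, then over $\tau$, and finally over $|e\cdot w|\le r$. The result is $O(r/|e\cdot v|)$.

This proves the claim and the theorem. $\square$

The convexity used above has a classical counterpart in the theory of linear point billiards [FKM17].

### 3.2. Statement of the expansion

Let $T$ be large, and set
$$\|f\|_k=\sum_{|\beta|+|\beta'|\le k}\|(x/T^2)^\beta(p/T)^{\beta'}f\|_{L^2}.$$
Commuting these monomials with $H$ gives $\|U(t)f\|_k\lesssim(1+|t|/T)^{2k}\|f\|_k$.

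A family $A(t)$, $0<t\le T$, has *order* $s$ if for every $k$ there is $k'$ with
$$\int_0^T\|A(t)\|_{k'\to k}\,dt\lesssim T^s.$$
It is *negligible* if it has every order. We use the same words for time-independent operators. The following facts are immediate.

- Families of finite order form an algebra under convolution, and the negligible ones form an ideal.
- Since $\|f\|_k^2\lesssim\|f\|_0\|f\|_{2k}$, a family of finite order whose $L^2$ operator norm is $O(T^{-\infty})$ is negligible.
- By Fourier inversion, $f(\mathsf H)$ has order $0$ for $f\in\mathcal S$ and $\lambda\ge T^{-1/2}$.
- The operators $1-\chi(|x|/T^3)$ and $1-\chi(H/T^4)$ are negligible, and so is the contribution of times $t\le e^{-\log^2T}$.

A family has an *expansion of weight $w$* if, up to a negligible family, it is an integral of chains against a measure of total variation $O(w)$. The lengths of the chains and the constants of the bumps must be independent of $T$.

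For fixed $T$, all amplitudes below have uniformly bounded derivatives, and all links are supported away from $t=0$. These integrals therefore converge on Sobolev spaces, and they can be multiplied termwise.

**Theorem 3.2.** *For every $\varepsilon>0$, the family $U(t)$ has an expansion of weight $T^\varepsilon$.*

We argue by induction on $n$. If $V=0$, a dyadic partition in time suffices. If the spaces $X^\alpha$ do not span $X$, we take the tensor product of a lower-dimensional expansion with the free propagator. This operation preserves chains and negligible families. So assume that the $X^\alpha$ span $X$.

**The case $n=1$.** Let $f_\pm$ be the Jost solutions, and let $\mathsf t,\mathsf r_\pm$ be the transmission and reflection coefficients. We use the following facts from [DT79] and [EKMT16, §§2–3]:
$$K_t(x,y)=\frac1{2\pi}\int e^{-itk^2}\mathsf t(k)f_+(x,k)f_-(y,k)\,dk,$$
$$\mathsf t(k)f_\pm(x,k)=f_\mp(x,-k)+\mathsf r_\mp(k)f_\mp(x,k),$$
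and $\mathsf t,\mathsf r_\pm$ are Fourier transforms of finite measures. The first formula is usually stated for $x\ge y$. It holds for all $x,y$, because the even part in $k$ of $\mathsf tf_+f_-$ solves the eigenvalue equation in both variables. Moreover,
$$f_\pm(x,k)=e^{\pm ikx}\Big(1\pm\int_0^{\pm\infty}B_\pm(x,s)e^{\pm2iks}ds\Big),$$
where $B_\pm$ and all its derivatives decrease rapidly on $\{\pm x\ge-1,\ \pm s\ge0\}$.

Use a partition of unity in $x$ and in $y$, subordinate to the half-lines $\{\pm x\ge-1\}$. By the scattering relations and the symmetry of $K_t$, we can arrange that $f_\pm$ occurs only on its own half-line. Then $K_t$ is an integral, against a finite measure, of kernels
$$c(x)\,c'(y)\,K_t^0(x\pm y+s),$$
where $c,c'$ range over a bounded set of symbols of order zero. Dyadic partitions in $t,x,y$ give an expansion of weight $\log^4T$.

**Conventions for $n\ge2$.** Put $R=T^\varepsilon$. It suffices to obtain the weight $R^C$, with $C$ independent of $\varepsilon$.

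We replace each $V_\alpha$ by $V_\alpha\,\chi(|x^\alpha|/\sqrt R)$. This changes the propagators and spectral cutoffs of all subsystems negligibly. Lemma 2.1 and the induction hypothesis remain valid. Lemma 2.2 remains valid up to $O(T^{-\infty})$, for $t\le T$ and $\lambda\ge T^{-1/2}$.

Let $\lambda_0$ be the power of $2$ in $[T^{-1/2},2T^{-1/2})$. Let $\phi_*(s)=\chi(s)-\chi(4s)$ for $s\ge0$, extended by zero. Decompose
$$1=\chi(H/\lambda_0^2)+\sum_{\lambda_0<\lambda\le1}\phi_*(H/\lambda^2)+(1-\chi(H)).\tag{3.1}$$
Let $\Phi$ be one of these $O(\log T)$ pieces. Attach to it the frequency $\lambda_0$, $\lambda$ or $1$, respectively, and denote this frequency by $\lambda$. Set
$$b=R/\lambda,\qquad\chi_b=\chi(m/b),$$
where $m$ is given by (2.4) for a fixed set $\mathcal P$. We must expand $\Phi U(t)$.

### 3.3. Spectral cutoffs and the region near the origin

At low energy, the kernel of $f(\mathsf H)$ is not smooth at scale $1/\lambda$, because it varies rapidly across the collision planes. As for the Plancherel density in [AZ20, AMPVZ23], the remedy is to differentiate along directions parallel to the nearby planes.

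Let $\Sigma$ be the union of orthonormal bases of the spaces $X^\alpha$. Call a vector $e$ *admissible at $x$* if
$$|e|\le1/\lambda\qquad\text{and}\qquad|\ell\cdot e|\le\langle\ell\cdot x\rangle/R\quad\forall\,\ell\in\Sigma.$$

**Lemma 3.3.** *Let $\lambda\le1$, and let $F$ be the kernel of $f(\mathsf H)$. Every iterated derivative of $F(x,y)$, taken in each variable along vectors admissible at the corresponding point, is $O(\lambda^n)$. The constants depend on $f$ only through the numbers $\sup_{s\ge0}\langle s\rangle^k|f(s)|$.*

*Proof.* Domination of heat kernels gives $\|(1+\mathsf H)^{-n}\|_{L^2\to L^\infty}\lesssim\lambda^{n/2}$. Hence $|\mathsf H_x^i\mathsf H_y^jF|\lesssim\lambda^n$, and we may treat the two variables successively.

Fix $x$. Choose inductively $\ell_i\in\Sigma$ minimizing $|\ell\cdot x|$ among the vectors outside the span of $\ell_1,\dots,\ell_{i-1}$. Let $(\Lambda_i)$ be the dual basis, and set
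$$\rho_i=\min\{\max(1,\langle\ell_i\cdot x\rangle/R),\,1/\lambda\}.$$
These numbers increase with $i$. Every admissible vector is a combination of the $\rho_i\Lambda_i$ with coefficients at most $1$ in modulus.

For each $\alpha$, either $\Lambda_i\in X_\alpha$, or $|x^\alpha|\ge|\ell_i\cdot x|$. If $\rho_i>1$, the second alternative forces $V_\alpha$ to vanish on $B(x,\rho_i)$. Thus $\partial_{\Lambda_i}$ commutes with $H$ on this ball. By (2.1), if all functions $(\rho_i^2H)^ju$ are bounded there, then the same holds for $\rho_i\partial_{\Lambda_i}u$ on a smaller ball.

Differentiate first along $\Lambda_n$, then along $\Lambda_{n-1}$, and so on. Once $\rho_i=1$, use ordinary interior regularity. $\square$

Take a partition of unity on $\mathbb R$ by bumps on intervals of length at most $R^{-2}\langle s\rangle$, for all $s$ in the interval. We can arrange that $O(R^2\log T)$ of them meet $[-T^4,T^4]$. Evaluate these bumps at $\ell\cdot x$ and multiply over $\ell\in\Sigma$. We obtain a partition of unity by bumps on convex *cells*, at most $R^C$ of which meet $\{|x|\le T^4\}$.

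**Lemma 3.4.** (i) *Up to a negligible operator, $\Phi$ is an integral of products of a bump and a translation, against a measure of total variation at most $R^C$.*

(ii) *The family $\chi_bU(t)\Phi\chi_b$ has an expansion of weight $R^C$.*

*Proof.* (i) The identity is multiplication by a bump on $X$, so it suffices to treat $\phi(\mathsf H)$ with $\phi\in C_c^\infty$ and $\lambda\le1$. Write this operator as an integral of $\cos(u\sqrt H)$, and insert the factor $\chi(u/b)$. The error is negligible. The new kernel $F$ satisfies Lemma 3.3, vanishes for $|x-y|>2b$, and depends only on the potential in $B(x,3b)$.

Fix $|z|\le2b$. Near a point $x$, the function $F(x,x-z)$ is invariant in all directions orthogonal to
$$\Sigma_x=\{\ell\in\Sigma:|\ell\cdot x|\le5b\}.$$
Let $e$ be a difference of two points in a cell containing $x$, and also of two points in a cell containing $x-z$. Its projection on the span of $\Sigma_x$ has length $O(b/R^2)$. This projection is admissible at both $x$ and $x-z$.

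Consequently, after a cutoff to $|x|\lesssim T^3$, the function $\lambda^{-n}F(x,x-z)$ is a sum of $R^C$ bumps in $x$. Integration in $z$ costs $\lambda^nb^n=R^n$.

(ii) We may insert the factor $\chi(t/b^2)$. For the lowest piece in (3.1), it equals $1$. For the other pieces, the error is negligible by Lemma 2.2(ii). Here the top piece is first decomposed into dyadic frequencies up to $O(T^2)$.

Consider $U(t)\phi(\mathsf H)$ with $\lambda\le1$, and let $F_t$ be its kernel. Partition time into intervals of length at most $R^{-2}t\lesssim\lambda^{-2}$, and space into cells. By Lemma 3.3, $\lambda^{-n}\chi(t/b^2)\chi_b(x)F_t(x,y)\chi_b(y)$ is a sum of $R^C$ bumps, up to negligible small times.

The function
$$G(t,w)=\int e^{-|z|^2/4b^2}K_t^0(w-z)\,dz=(1+it/b^2)^{-n/2}e^{-|w|^2/4(b^2+it)}$$
is bounded below for $t\le2b^2$ and $|w|\le4b$. It is smooth there at the scales $b^2$ and $b$. Hence
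$$F_t(x,y)=\int e^{-|z|^2/4b^2}\,\frac{F_t(x,y)}{G(t,x-y)}\,K_t^0(x-y-z)\,dz$$
gives an integral of links of weight $R^C$.

For the top piece, it remains to treat $\chi_RU(t)\chi_R$ for $t\le2R^2$. By Lemma 2.1 and (2.2), each derivative $t\partial_t,\partial_x,\partial_y$ of its amplitude costs a fixed power of $R$. A partition of mesh $R^{-C}$ in $(\log t,x,y)$ gives the expansion. $\square$

### 3.4. Long chains away from the origin

A classical particle reflected by the collision planes can only sweep a bounded angle around the origin. We need a quantum version of this fact which is uniform at low energy. See [Vas01] for propagation results at fixed energy.

In this subsection, $\lambda\ge T^{-1/2}$ is any dyadic frequency. We consider scales $r\gtrsim R\max(1,1/\lambda)$ and put $\hbar=1/\lambda r\lesssim1/R$.

A differential operator $P=\sum q_\beta(x)(p/\lambda)^\beta$ is *tangential at scale $r$* if:

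- $|\partial^{\beta'}q_\beta|\lesssim r^{-|\beta'|}$;
- for a fixed $c>0$ and every $\alpha$, it involves only $x_\alpha$ and $p_\alpha$ on the slab $\{|x^\alpha|<cr\}$.

Such operators commute with the truncated potentials. They form an algebra, in which every commutator is $\hbar$ times a tangential operator. The same is true of $\operatorname{ad}P=[-\Delta/\lambda^2,P]$.

On a ball of radius $1/\lambda$, the operator $P$ differentiates only in directions along which the potential is invariant. Hence (2.1) gives, for any subsystem $H'$,
$$\|Pu\|\lesssim\sum_{j\le C}\|\mathsf H'^ju\|_{L^2(\Omega)},\tag{3.2}$$
where $\Omega$ is the $1/\lambda$-neighborhood of $\operatorname{supp}P$.

Let $H''$ be a subsystem equal to $H'$ near $\operatorname{supp}P$. Expand $e^{is\mathsf H''}Pe^{-is\mathsf H'}g(\mathsf H')$ by Taylor's formula and use (3.2). For $f,g\in C_c^\infty$, we obtain
$$f(\mathsf H'')Pg(\mathsf H')=\sum_{j<k}\frac{\operatorname{ad}^jP}{j!}\,(f^{(j)}g)(\mathsf H')+O(\hbar^k).\tag{3.3}$$
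The remainder is $O(\hbar^k)$ from $L^2$ into the domain of every power of $\mathsf H''$.

Let $\mathcal A(H')$ consist of the operators which, for every $k$, are finite sums of terms $Pf(\mathsf H')$ up to such a remainder. By (3.2) and (3.3), it is an algebra of uniformly bounded operators, and
$$[\mathcal A(H'),\mathcal A(H')]\subset\hbar\,\mathcal A(H').\tag{3.4}$$

**Theorem 3.5.** *For every $\delta_0>0$, there is an integer $\nu$, independent of $\varepsilon$, with the following property. Let $H_0,\dots,H_\nu$ be subsystems, with propagators $U_i$. Let $Q_0,\dots,Q_\nu$ be tangential at scales $r_i$ and supported in $\{r_i/8\le|x|\le8r_i\}$. Assume that*

- *$H_i=H_{i+1}$ near $\operatorname{supp}Q_i$, for $0\le i<\nu$;*
- *the supports of $Q_{i-1}$ and $Q_i$ make an angle at least $\delta_0$, for $2\le i\le\nu$.*

*Then, for all $\tau_i\in[0,T]$,*
$$\|Q_\nu U_\nu(\tau_\nu)Q_{\nu-1}\cdots U_1(\tau_1)Q_0\,\phi_*(\mathsf H_0)\|=O(T^{-\infty}).$$
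*If $\lambda=\lambda_0$, the same holds with $\chi$ in place of $\phi_*$.*

*Proof.* **Energy and durations.** Set $\phi_0=\phi_*$. Choose cutoffs $\phi_i$ supported in $[\frac1{16},16]$, with $\phi_{i+1}=1$ near $\operatorname{supp}\phi_i$. By (3.3), the product equals
$$Y_\nu U_\nu(\tau_\nu)\cdots U_1(\tau_1)Y_0+O(T^{-\infty}),\qquad Y_i=Q_i\phi_i(\mathsf H_i).$$
The $Y_i$ are bounded. By (3.2) and Lemma 2.2, the product is $O(T^{-\infty})$ unless
$$\lambda\tau_i\asymp\max(r_{i-1},r_i)\qquad(2\le i\le\nu).\tag{3.5}$$
The constants here are independent of $\nu$.

For $\lambda=\lambda_0$ and $\phi_0=\chi$, take the $\phi_i$ supported in $[-16,16]$. Lemma 2.2(i) then suffices, because $\lambda\tau_i\le2\sqrt T\ll r_i$. We now assume (3.5).

**A convex function for each segment.** Take $\mathcal P'$ from Lemma 2.3 with $\delta=\delta_0/4$, and let $m'$ be the associated function (2.4). Fix $i\ge2$, and introduce:

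- the affine function $\rho(t)$ on $[0,\tau_i]$ with $\rho(0)=r_{i-1}$ and $\rho(\tau_i)=r_i$;
- an endpoint $t_0\in\{0,\tau_i\}$ at which $\rho$ is minimal;
- the set $\mathcal P_i'$ of vectors in $\mathcal P'$ within angle $\delta_0/2$ of $\operatorname{supp}Q_i$.

By (3.5), $|\rho'|\lesssim\lambda$ and $\lambda|t-t_0|\lesssim\rho(t)$. For a small constant $\kappa>0$, set
$$m_i(t,x)=\mathbb E\max\Big\{\frac{\rho(t)}{32},\ \max_{\Lambda\in\mathcal P'}\big(\xi_\Lambda\Lambda\cdot x-\kappa\lambda(t-t_0)\mathbf 1_{\mathcal P_i'}(\Lambda)\big)\Big\}.$$
This function is convex in $(t,x)$. Writing it as an integral over $s\ge\rho/32$, as in (2.4), we see that it is smooth and that
$$|(\partial_t/\lambda)^j\partial_x^\beta m_i|\lesssim\rho^{1-j-|\beta|}\qquad(j+|\beta|\ge1).$$

Choose $\kappa$ small, independently of $\nu$. Then a vector $\Lambda$ can attain the maximum only if $|x|\gtrsim\rho$ and $\Lambda,x$ satisfy the hypothesis of Lemma 2.3. This has three consequences.

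- The function $m_i$ is independent of $x^\alpha$ on $\{|x^\alpha|<c\rho\}$.
- Near $\{0\}\times\operatorname{supp}Q_{i-1}$, we have $m_i=m'$.
- Near $\{\tau_i\}\times\operatorname{supp}Q_i$, we have $m_i=m'-\kappa\lambda(t-t_0)$.

Let $\mathbf D=\partial_t+i[H_i,\cdot\,]$. The operator
$$M_i(t)=\lambda^{-1}\mathbf Dm_i=\lambda^{-1}(\partial_tm_i+\nabla m_i\cdot p+p\cdot\nabla m_i)$$
is tangential at scale $\rho(t)$, and
$$M_i(\tau_i)=M_{i+1}(0)-\kappa\qquad\text{near }\operatorname{supp}Q_i.\tag{3.6}$$
With $\hbar=1/\lambda\rho(t)$, convexity gives
$$\mathbf DM_i=\lambda^{-1}\big\{(1,2p)\,\nabla^2_{t,x}m_i\,(1,2p)^{\top}-\Delta^2m_i\big\}\ge-C\lambda^2\hbar^3.$$

Take $\widetilde\phi$ as in the proof of Lemma 2.2, and put
$$B_i(t)=\widetilde\phi(\mathsf H_i)M_i(t)\widetilde\phi(\mathsf H_i)\in\mathcal A(H_i).$$
Then $\|B_i\|\le C_2$, with $C_2$ independent of $\nu$. Moreover $\mathbf DB_i\in\lambda^2\hbar\,\mathcal A(H_i)$ and $\mathbf DB_i\ge-C\lambda^2\hbar^3$.

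**Propagation along a segment.** Let $\sigma=k\log T$, with $k$ arbitrary. For $0\le s\le\sigma$, Taylor's formula to order $l$ and (3.4) give
$$\|e^{-sB_i}(\mathbf DB_i)e^{sB_i}-\mathbf DB_i\|\lesssim\lambda^2\hbar\,\big(\sigma\hbar+(\sigma\hbar)^le^{2C_2\sigma}\big).$$
Since $\hbar\lesssim T^{-\varepsilon}$, the right-hand side is $O(\sigma\lambda^2\hbar^2)$ for $l$ large.

If $u(t)=U_i(t)u(0)$, then $v=e^{-\sigma B_i}u$ solves
$$(\partial_t+iH_i)v=-\int_0^\sigma e^{-sB_i}(\mathbf DB_i)e^{sB_i}\,ds\;v.$$
Hence $\frac d{dt}\|v\|^2\le C\sigma^2\rho^{-2}\|v\|^2$. By (3.5),
$$\int_0^{\tau_i}\rho^{-2}dt=\frac{\tau_i}{r_{i-1}r_i}\lesssim\frac1R.$$
Therefore
$$\|e^{-\sigma B_i(\tau_i)}U_i(\tau_i)e^{\sigma B_i(0)}\|\lesssim1.\tag{3.7}$$

**Passage to the next segment.** Let $Y=Pf(\mathsf H_i)$, where $P$ is tangential at scale $r_i$, $\operatorname{supp}P\subset\operatorname{supp}Q_i$ and $\operatorname{supp}f\subset\operatorname{supp}\phi_i$. By (3.3) and (3.6),
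$$(B_{i+1}(0)-\kappa)Y-YB_i(\tau_i)$$
is $\hbar$ times a sum of operators of the same form, up to any power of $\hbar$. Its leading contribution comes from commutators with $M_i(\tau_i)$.

Iterating, we see that the $l$-th derivative at $s=0$ of $e^{-s(B_{i+1}(0)-\kappa)}Y_ie^{sB_i(\tau_i)}$ is $O(\hbar^l)$. Taylor's formula, as above, yields
$$\|e^{-\sigma B_{i+1}(0)}Y_ie^{\sigma B_i(\tau_i)}\|\lesssim e^{-\kappa\sigma}.\tag{3.8}$$

By (3.7) and (3.8), the whole product is $O(e^{(2C_2-(\nu-2)\kappa)\sigma})$. Choose $\nu$ with $(\nu-2)\kappa\ge2C_2+1$. The product is then $O(T^{-k})$ for every $k$. $\square$

### 3.5. Gluing

We complete the proof of Theorem 3.2 by iterating a parametrix until propagation removes its error. A device of this kind is used for resolvents in [DV12].

Choose smooth nonnegative functions $\theta,\widetilde\theta$ such that:

- $\theta=0$ below $1-\gamma/4$, and $\theta=1$ above $1-\gamma/8$;
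- $\widetilde\theta=0$ below $1-\gamma$, and $\widetilde\theta=1$ above $1-\gamma/2$.

For $\Lambda\in\mathcal P$, set
$$J_\Lambda=(1-\chi_b)\frac{\theta(\Lambda\cdot x/m)}{\sum_{\Lambda'}\theta(\Lambda'\cdot x/m)},\qquad\widetilde J_\Lambda=(1-\chi_{b/8})\,\widetilde\theta(\Lambda\cdot x/m).$$
Then $\sum J_\Lambda=1-\chi_b$, and $\widetilde J_\Lambda=1$ on $\operatorname{supp}J_\Lambda$. In the region $\{m\ge b\}$, the supports of $J_\Lambda$ and $\nabla\widetilde J_\Lambda$ make an angle at least some $\delta_0>0$, which depends only on $\mathcal P$. Let $\nu$ be given by Theorem 3.5.

Let $H_\Lambda$ be the subsystem which keeps the $V_\alpha$ with $\Lambda\in X_\alpha$. By Lemma 2.3, $H=H_\Lambda$ near $\operatorname{supp}\widetilde J_\Lambda$. The potential of $H_\Lambda$ is invariant along $\Lambda$. Hence its propagator $U_\Lambda$ has an expansion of weight $R$, by induction.

Put
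$$W=\sum_\Lambda\widetilde J_\Lambda U_\Lambda J_\Lambda,\qquad Z=i\sum_\Lambda[\Delta,\widetilde J_\Lambda]U_\Lambda J_\Lambda,\qquad S=\sum_{j=0}^{\nu}Z^{*j}.$$
Duhamel's formula gives $U=W+U\chi_b+U*Z$. Iterating and transposing kernels, we obtain
$$U=(W+U\chi_b)*S+U*Z^{*(\nu+1)},$$
$$U=S^\top*(W^\top+\chi_bU)+(Z^\top)^{*(\nu+1)}*U.$$

We claim that $(Z^\top)^{*(\nu+1)}*U\Phi$ and its transpose are negligible. Both have finite order. Up to negligible errors, we may cut off every commutator to $m\lesssim T^3$, and restrict $\Phi$ to frequencies $O(T^2)$.

Decompose dyadically in $m$ and, for the top piece of (3.1), in frequency. We obtain $O(\log^CT)$ time integrals of products as in Theorem 3.5, multiplied by fixed powers of $T$. In these products, $Q_0$ is a dyadic piece of $[\Delta,\widetilde J_{\Lambda_1}]$, and $Q_i$ is a dyadic piece of $[\Delta,\widetilde J_{\Lambda_{i+1}}]J_{\Lambda_i}$. These operators are tangential by the dichotomy, and their supports are separated as required. Thus the $L^2$ operator norm is $O(T^{-\infty})$. This bound is invariant under transposition, which proves the claim.

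Consequently, up to a negligible family,
$$\Phi U=\Phi W*S+S^\top*\big(W^\top\Phi\chi_b+\chi_bU\Phi\chi_b\big)*S.\tag{3.9}$$
After truncation at $|x|\asymp T^3$, each cutoff in (3.9) is a sum of $O(\log T)$ bumps. Since $n\ge2$, each commutator $[\Delta,\widetilde J_\Lambda]$ is a sum of $O(\log T)$ gates with $Y=X$. Exactly one commutator stands at each convolution sign. Bumps and translations are absorbed into the adjacent links.

Insert Lemma 3.4 and the expansions of the $U_\Lambda$, which occur at most $2\nu+1$ times in each term. We obtain an expansion of $\Phi U$ of weight $R^C$, with $C$ independent of $\varepsilon$. Summing over (3.1) proves Theorem 3.2. $\square$

## 4. Pointwise estimates of the Schrödinger kernel

### 4.1. Global decay

*Proof of Theorem 1.1.* Lemma 2.1 covers $t\le2$. Let $t\ge2$, and fix $x,y$.

Delete successively the potentials for which $|x^\alpha|+|y^\alpha|\ge t^{C_0}$. By Lemma 2.1, this changes $K_t(x,y)$ by $O(t^{-n/2})$. The remaining kernel is free in the directions orthogonal to all remaining spaces $X^\alpha$. We factor out these directions. Since there are finitely many subsystems, we may thus assume that $|x|+|y|\lesssim t^{C_0}$.

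By Lemma 2.1 and (2.2), the gradient of $K$ is $O(t^{C_3})$ within distance $1$ of $(t,x,y)$, for some fixed $C_3$. Take $T=t^{C_4}$, with $C_4\ge C_0+C_3+n+2$.

Let $\delta_x,\delta_y$ be mollifiers at scale $1/T$, centered at $x$ and $y$. They have $L^1$ norm one, and all their norms $\|\cdot\|_k$ are $O(T^{n/2})$. Theorems 3.1 and 3.2 give
$$|K_t(x,y)|\le T\int_t^{t+1/T}|\langle\delta_x,U(s)\delta_y\rangle|\,ds+O(t^{C_3}/T)\lesssim T^\varepsilon t^{-n/2}.$$
Since $C_4$ does not depend on $\varepsilon$, the upper bound follows.

For the lower bound, fix $0\ne f\in\mathcal S$. Then $\||x|U(t)f\|\lesssim t$ for $t\ge1$. Hence half of the mass of $U(t)f$ lies in a ball of radius $O(t)$, and $\|U(t)f\|_\infty\gtrsim t^{-n/2}$. $\square$

### 4.2. Local decay on the line

We now take $H$ as in Theorem 1.3, and denote its heat kernel by $h_s$. Notice that $D=n+2\binom N2$. As in [BB21], we combine a heat kernel bound with the low-energy Mourre estimate.

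**Lemma 4.1.** *For $\lambda\le1$ and every $k\ge0$,*
$$\|\langle\lambda\,\cdot\,\rangle^kh_{\lambda^{-2}}(\cdot,y)\|_{L^2}\lesssim\langle y\rangle^{D+k}\lambda^{D/2}.$$

*Proof.* We construct a supersolution. Let $x^+$ be the decreasing rearrangement of $x$. For a large constant $L$, set $z_i=x_i^++L(\frac{N+1}2-i)$ and
$$u_0(s,x)=s^{-D/2}e^{-|z|^2/4s}\prod_{i<j}(z_i-z_j),\qquad s\ge L^2.$$
This function is positive and continuous, and it solves the free heat equation in each chamber.

Fix $a>0$ such that every $V_{ij}$ has positive integral over $[-a,a]$. For $L\ge a$, we have
$$|(\partial_i-\partial_j)\log u_0|\le C/L\qquad\text{on }\{|x_i-x_j|\le a\}.$$
In particular,
$$(\Delta-\partial_s)u_0\le CL^{-1}u_0\sum_{i<j}\delta(x_i-x_j).$$

Choose $C_{ij}>0$ so that the measure $(C_{ij}V_{ij}-1)\mathbf 1_{[-a,a]}-\delta$ has total integral zero. It is then the second derivative of a bounded function $g_{ij}$, with $g_{ij}'$ supported in $[-a,a]$. Put
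$$u=u_0\exp\Big(\eta\sum_{i<j}g_{ij}(x_i-x_j)\Big).$$
Then
$$\frac{(\Delta-\partial_s)u}{u}\le\sum_{i<j}\Big\{\Big(\frac CL-2\eta\Big)\delta+\Big(\frac{C\eta}L+C\eta^2-2\eta\Big)\mathbf 1_{[-a,a]}+2\eta C_{ij}V_{ij}\Big\}(x_i-x_j).$$
Take $\eta$ small, and then $L$ large. The right-hand side is at most $V$, so $u$ is a supersolution.

The Gaussian bound gives $h_1(x,y)\lesssim\langle y\rangle^Du(L^2\langle y\rangle^2,x)$. By comparison,
$$h_s(x,y)\lesssim\langle y\rangle^Du(s-1+L^2\langle y\rangle^2,x)\qquad(s\ge1).$$
Finally $\|\,|x|^ku(s,\cdot)\|_{L^2}\lesssim s^{k/2-D/4}$, and the lemma follows. $\square$

*Proof of Theorem 1.3.* Decompose $U(t)$ into a piece at frequencies $\lesssim t^{-1/2}$ and dyadic pieces at higher frequencies $\lambda$. Write each piece as $e^{-\mathsf H}U(t)\phi(\mathsf H)e^{-\mathsf H}$. Its kernel at $(x,y)$ is
$$\big\langle h_{\lambda^{-2}}(\cdot,x),\,U(t)\phi(\mathsf H)\,h_{\lambda^{-2}}(\cdot,y)\big\rangle.$$
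If $\lambda^2t\le C_1$, or for the lowest piece, use the Cauchy–Schwarz inequality. Otherwise split both heat kernels at the radius $r=\lambda t/C_1$, and apply Lemma 2.2(ii) to the inner parts.

Use Lemma 4.1 for $\lambda\le1$, and the Gaussian bound for $\lambda>1$. Up to the factor $\langle x\rangle^{D+k}\langle y\rangle^{D+k}$, we obtain
$$\sum_{\lambda\le1}\lambda^D\langle\lambda^2t\rangle^{-k}+\sum_{\lambda>1}\lambda^n(\lambda t)^{-k}\lesssim t^{-D/2},$$
provided that $k>D$. This is the upper bound.

Assume now that the potentials have compact support. Then $V$ vanishes on a translate of a chamber, and $h_s$ dominates the Dirichlet heat kernel of this translate. By the method of images, the latter kernel is $\asymp s^{-D/2}$ on compact interior sets as $s\to\infty$. Since $h_1>0$, we deduce that $h_s(x,x)\gtrsim s^{-D/2}$ for each $x$ and all large $s$.

Extend the function $e^{-E}$, $E\ge0$, to a Schwartz function on $\mathbb R$ whose moments vanish up to a large order. Write this extension as $\int g(u)e^{-iuE}du$, where $g$ vanishes to high order at $0$. Then
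$$h_s(x,x)=\int g(u)K_{su}(x,x)\,du.$$
We know that $|K_t(x,x)|\lesssim|t|^{-D/2}$ for all $t\neq0$. If $t^{D/2}K_t(x,x)$ tended to $0$, dominated convergence would give $h_s(x,x)=o(s^{-D/2})$. This contradiction completes the proof. $\square$

## References

[AMPVZ23] J.-Ph. Anker, S. Meda, V. Pierfelice, M. Vallarino, H.-W. Zhang, Schrödinger equation on non-compact symmetric spaces, *J. Differential Equations* 356 (2023).

[AZ20] J.-Ph. Anker, H.-W. Zhang, Wave equation on general noncompact symmetric spaces, preprint (2020); *Amer. J. Math.* 146 (2024).

[BB21] J.-M. Bouclet, N. Burq, Sharp resolvent and time-decay estimates for dispersive equations on asymptotically Euclidean backgrounds, *Duke Math. J.* 170 (2021).

[BH10] J.-F. Bony, D. Häfner, Low frequency resolvent estimates for long range perturbations of the Euclidean Laplacian, *Math. Res. Lett.* 17 (2010).

[BL14] A. M. Budylin, S. B. Levin, To the question of the existence and uniqueness of the three one-dimensional quantum particles scattering problem solutions, interacting by finite repulsive pair potentials, arXiv:1412.4412.

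[BNW88] J. Bruna, A. Nagel, S. Wainger, Convex hypersurfaces and Fourier transforms, *Ann. of Math.* 127 (1988).

[DG97] J. Dereziński, C. Gérard, *Scattering theory of classical and quantum N-particle systems*, Springer, 1997.

[DT79] P. Deift, E. Trubowitz, Inverse scattering on the line, *Comm. Pure Appl. Math.* 32 (1979).

[DV12] K. Datchev, A. Vasy, Gluing semiclassical resolvent estimates via propagation of singularities, *Int. Math. Res. Not.* (2012).

[EKMT16] I. Egorova, E. Kopylova, V. Marchenko, G. Teschl, Dispersion estimates for one-dimensional Schrödinger and Klein–Gordon equations revisited, *Russian Math. Surveys* 71 (2016).

[FH82] R. Froese, I. Herbst, Exponential bounds and absence of positive eigenvalues for N-body Schrödinger operators, *Comm. Math. Phys.* 87 (1982).

[FKM17] J. Féjoz, A. Knauf, R. Montgomery, Lagrangian relations and linear point billiards, *Nonlinearity* 30 (2017).

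[Gra90] G. M. Graf, Asymptotic completeness for N-body short-range quantum systems: a new proof, *Comm. Math. Phys.* 132 (1990).

[GS04] M. Goldberg, W. Schlag, Dispersive estimates for Schrödinger operators in dimensions one and three, *Comm. Math. Phys.* 251 (2004).

[Hon17] Y. Hong, Strichartz estimates for N-body Schrödinger operators with small potential interactions, *Discrete Contin. Dyn. Syst.* 37 (2017).

[HSS99] W. Hunziker, I. M. Sigal, A. Soffer, Minimal escape velocities, *Comm. Partial Differential Equations* 24 (1999).

[JSS91] J.-L. Journé, A. Soffer, C. D. Sogge, Decay estimates for Schrödinger operators, *Comm. Pure Appl. Math.* 44 (1991).

[PSS81] P. Perry, I. M. Sigal, B. Simon, Spectral analysis of N-body Schrödinger operators, *Ann. of Math.* 114 (1981).

[RSS05] I. Rodnianski, W. Schlag, A. Soffer, Dispersive analysis of charge transfer models, *Comm. Pure Appl. Math.* 58 (2005).

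[Sch05] W. Schlag, Dispersive estimates for Schrödinger operators in dimension two, *Comm. Math. Phys.* 257 (2005).

[SS87] I. M. Sigal, A. Soffer, The N-particle scattering problem: asymptotic completeness for short-range systems, *Ann. of Math.* 126 (1987).

[SW23] E. Skibsted, X. P. Wang, Spectral analysis of N-body Schrödinger operators at two-cluster thresholds, arXiv:2304.11904.

[Vas01] A. Vasy, Propagation of singularities in many-body scattering, *Ann. Sci. École Norm. Sup.* 34 (2001).

[Wed00] R. Weder, $L^p$–$L^{p'}$ estimates for the Schrödinger equation on the line and inverse scattering for the nonlinear Schrödinger equation with a potential, *J. Funct. Anal.* 170 (2000).

[Yaf93] D. Yafaev, Radiation conditions and scattering theory for N-particle Hamiltonians, *Comm. Math. Phys.* 154 (1993).

[Zha23] Z. Zhao, On Strichartz estimate for many body Schrödinger equation in the waveguide setting, arXiv:2301.13429.

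[Zwo12] M. Zworski, *Semiclassical analysis*, Amer. Math. Soc., 2012.
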